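\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathbb L}
\newcommand{\Qb}{{\overline{\mathbb Q}}}
\newcommand{\Lb}{{\overline L}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
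\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\pie}{\pi_1^{\text{\rm\'et}}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Disc}{Disc}
\DeclareMathOperator{\Frac}{Frac}

\title{Lefschetz hyperplane theorems for arithmetic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We establish the Lefschetz hyperplane theorem in Arakelov geometry, in every dimension, for the \'etale fundamental group and for \'etale cohomology with arbitrary finite coefficients. It compares a regular projective arithmetic variety $X$ with an arithmetically ample divisor $H$, to which a tube around $H(\C)$ is attached. For almost all small sections of a high power of an ample Hermitian line bundle, the tube may be omitted. In particular $\pie(H)\to\pie(X)$ is then an isomorphism as soon as $X$ has Krull dimension at least $3$. The arithmetic Lefschetz theorems of Ihara, Bost, and Bost--Charles concern dimension $2$ and the image of this map.

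We give two applications to arithmetic surfaces. Among the plane curves of a given degree, or the odd hyperelliptic curves of a given genus, $100\%$ have the property that their regular models over all rings of integers admit no geometrically non-trivial \'etale cover. Every finite group is the \'etale fundamental group of a regular projective arithmetic surface over $\Z$ with a section.
\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

\subsection{Ample divisors on arithmetic varieties and their analogues over function fields}

\subsubsection{} The subject of this paper is the \'etale topology of ample divisors in projective schemes over $\Z$.

Consider first a smooth projective variety $X$ of dimension $d$, flat over a projective curve, and an ample divisor $H$ in $X$. The Lefschetz hyperplane theorem asserts that the relative cohomology $H^i(X,H)$ vanishes for $i\le d-1$, and that $H$ and $X$ have the same fundamental group if $d\ge3$. Applying it to the fibers alone gives one degree less. The last degree is a global phenomenon, which depends on the completeness of the base curve.

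When the base is $\Spec\Z$ and $d$ is the Krull dimension, this last degree fails in general. If $H$ is the union of the coordinate hyperplanes in $X=\PP^{d-1}_\Z$, then $H^{d-1}(X,H;\Z/n)=\Z/n$. Regularity of $H$ is no remedy. The plane cubic:
$$y^2z+yz^2=x^3-x^2z-7820\,xz^2-263580\,z^3$$
is regular and has an \'etale cover of degree $5$, the minimal regular model of $X_0(11)$, whereas $\PP^2_\Z$ is simply connected. A correct statement has to involve the Archimedean place.

\subsubsection{} Such statements are known when $d=2$. Building on work of Harbater \cite{Har88}, Ihara \cite{Iha94} proved connectedness theorems for certain horizontal divisors. Bost \cite{Bos99} proved that the fundamental group of an arithmetic surface is generated by those of a horizontal divisor and of Archimedean neighborhoods of it, under a positivity condition in Arakelov geometry. Bost and Charles \cite[Chapter 9]{BC26} extended this to a theorem of Lefschetz--Nori type by means of their formal-analytic arithmetic surfaces.

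These results describe the \emph{image} of a morphism of fundamental groups. To our knowledge, neither the isomorphism in dimension $3$ nor the cohomological theorem in higher dimension has had an arithmetic counterpart. We provide both.

\subsection{Definitions and main results}

\subsubsection{} By an \emph{arithmetic variety} we mean a flat projective $\Z$-scheme $X$ of pure Krull dimension $d\ge2$, possibly disconnected. This includes schemes over the ring of integers of any number field. We use the following condition, which holds when $X$ is regular:

\smallskip
\noindent $\mathbf R$: \emph{$X$ is a local complete intersection, and is regular outside a finite set of closed points.}
\smallskip

A Hermitian line bundle $\Lb=(L,\|\cdot\|)$ on $X$, with continuous metric, will be called \emph{ample} if $L$ is ample and if, for some $\varepsilon>0$ and all large $n$, the $\Z$-module $H^0(X,L^n)$ has a basis of sections of sup norm at most $e^{-\varepsilon n}$. This holds for the ample Hermitian line bundles of Zhang \cite{Zha95}; see \cite[Section 2.1]{Cha21}.

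\begin{mainthm}\label{thmA}
Let $X$ be an arithmetic variety of dimension $d$ satisfying $\mathbf R$, and let $\Lb$ be an ample Hermitian line bundle on $X$. Let $H$ be the divisor of a section $s$ of $L$ that is non-zero on each component of $X$, and let:
$$T:=\{x\in X(\C)\mid \|s(x)\|<1\}.$$

(1) For every locally constant sheaf $F$ of finite abelian groups on $X$, we have $H^i(X,H;F)=0$ for $i<d-1$, and the following restriction map is injective:
$$H^{d-1}(X,H;F)\longrightarrow H^{d-1}(T,H(\C);F).$$

(2) If $d\ge3$, restriction is a fully faithful functor from finite \'etale covers of $X$ to finite \'etale covers of $H$. A cover $Y\to H$ lies in its essential image if and only if $Y(\C)\to H(\C)$ extends to a topological covering of $T$.
\end{mainthm}

Nothing is assumed about the singularities of $H$ or about the order of $F$. The union of $H$ and $T$ plays the part of the formal-analytic surfaces of \cite{BC26}. For $d=2$, assertion (1) implies that this union is connected when $X$ is, which is a theorem of the kind proved in \cite{Bos99}.

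\subsubsection{} For most divisors the tube $T$ can be dispensed with. We say that $H$ is a \emph{Lefschetz divisor} if it satisfies the conclusions of the classical theorem:
\begin{enumerate}
\item[(i)] for every $F$ as above, $H^i(X,F)\to H^i(H,F)$ is bijective for $i<d-1$ and injective for $i=d-1$;
\item[(ii)] if $d\ge3$, restriction is an equivalence between the finite \'etale covers of $X$ and those of $H$.
\end{enumerate}
A section of $L$ over $X_\C$ is called \emph{transversal} if its zero scheme is a smooth divisor.

\begin{mainthm}\label{thmB}
Let $X$ be an arithmetic variety satisfying $\mathbf R$.

(1) Let $s$ and $s'$ be two sections of an ample line bundle on $X$. If $s'$ is transversal, and if $s+ts'$ is transversal for every $t\in\C$ with $|t|\le1$, then the divisor of $s$ is a Lefschetz divisor.

(2) Let $\Lb$ be an ample Hermitian line bundle on $X$. Among the sections of $\Lb^n$ of sup norm at most $1$, the proportion of those that define a Lefschetz divisor tends to $1$ as $n\to+\infty$.
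\end{mainthm}

The criterion in (1) is purely Archimedean: it says that $s$ is far from the discriminant. For instance, taking $s'=\sum x_i^n$, we find that $\sum a_ix_i^n=0$ is a Lefschetz divisor in $\PP^{d-1}_\Z$ whenever $|a_i|\ge2$ for all $i$. In particular it is simply connected if $d\ge3$.

The criterion is sharp in two respects, as one sees from the disconnected divisor of $s=xy$ in $\PP^1_\Z$. The choice $s'=s$ shows that the closed disk cannot be replaced by the open disk. The choice $s'=x^2$ shows that the transversality of $s'$ cannot be omitted.

Assertion (2) uses the same notion of density as the irreducibility theorem of Charles \cite{Cha21}.

\subsection{Applications to arithmetic surfaces}

\subsubsection{} The geometric part of the fundamental group of an arithmetic surface is known to be finite or trivial for some special curves. These include open subsets of the line \cite{Iha94}, elliptic curves \cite{KL81,BC26,Lu26}, and modular curves \cite{BC26}, \cite[Theorem 7.4.10]{CDT25}. In general, its open subgroups have finite abelianization \cite{Ste26}.

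Bost and Charles observed that no regular arithmetic surface with a section was known to have an infinite fundamental group. Such surfaces have recently been constructed by Chenal \cite{Che26} and by Keller and Pagano \cite{KP26}. The next theorem determines what happens for a typical curve.

\begin{mainthm}\label{thmC}
(1) Let $X$ be a smooth projective geometrically connected surface over $\Q$ and $L$ a very ample line bundle on $X$. Identify $H^0(X,L)$ with $\Q^N$ by a basis. For $a\in\Z^N$ outside a set of density zero, the divisor $C_a$ of $a$ is smooth and has the following property. For every number field $K\subset\Qb$ and every regular projective model $\cC$ of $C_{a,K}$ over $\cO_K$, the morphism:
$$\pie(C_{a,\Qb})\longrightarrow\pie(\cC)$$
factors through $\pie(X_\Qb)$. In particular it is trivial for $100\%$ of the plane curves of any given degree.

(2) Let $g\ge1$. For $a\in\Z^{2g+1}$ outside a set of density zero, and for every number field $K$, every regular projective model $\cC$ over $\cO_K$ of the curve:
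$$y^2=x^{2g+1}+a_1x^{2g}+\dots+a_{2g+1}$$
satisfies $\pie(\cC)\simeq\pie(\Spec\cO_K)$. In particular its regular projective models over $\Z$ are simply connected.
\end{mainthm}

The point is that a single exceptional set serves for the covers of all degrees and for all fields $K$. Hilbert's irreducibility theorem, by comparison, deals with finitely many covers at a time.

\subsubsection{} We finally obtain the arithmetic counterpart of Serre's theorem \cite{Ser58} on the fundamental groups of algebraic surfaces.

\begin{mainthm}\label{thmD}
Every finite group is the \'etale fundamental group of an integral regular projective arithmetic surface $\cC$ such that $\cC\to\Spec\Z$ has a section.
\end{mainthm}

\subsection{Contents of the paper}

Section \ref{secLocal} deals with the finite places. It shows that, in the critical degree, a relative cohomology class or a cover is controlled by the generic fiber. For covers we adapt Grothendieck's method \cite{SGA2}. For $\Z/\ell$-coefficients at a prime $p\ne\ell$ we use a theorem of Gabber. The case $p=\ell$ cannot be avoided over $\Spec\Z$, and we treat it by prismatic cohomology \cite{BS22}. Related uses of $p$-adic Hodge theory appear in \cite{CS24} and \cite{LL22}.

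Section \ref{secLine} contains the global ingredient, an extension theorem for sections of constructible sheaves on $\A^1_\Z$. It rests on the simplest case of Borel's rationality theorem \cite{Bor94}: a series in $\Z[[t]]$ of radius of convergence $>1$ is a polynomial. The use of such theorems to study covers goes back to \cite{Har88} and \cite{Iha94}.

In Section \ref{secPencil} we apply the extension theorem to the direct images attached to a pencil, and prove Theorems \ref{thmA} and \ref{thmB}. Section \ref{secAppl} proves Theorems \ref{thmC} and \ref{thmD}. It depends only on Section \ref{secLine}.

\subsection{Conventions and notation}

Cohomology of schemes with finite coefficients is \'etale cohomology. If $H$ is closed in $X$ and $j$ is the inclusion of its complement, we write $j_!F$ for $j_!j^*F$ and $H^i(X,H;F)$ for $H^i(X,j_!F)$. The letter $G$ denotes a finite group, and covers of degree $n$ are identified with $\mathfrak S_n$-torsors. Base points are omitted.

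For a proper morphism $f$, we freely use the base change, constructibility, and comparison theorems for $R^if_*$, and for the sheaf of sets $R^1f_*G$ \cite[XII, XIV, XVI]{SGA4}.

We denote by $D$ the closed unit disk in $\C$. Densities in $\Z^N$ are computed in the cubes $[-B,B]^N$, with $B\to+\infty$. Nodal curves are reduced and may be smooth.

\section{Ample divisors at the finite places}\label{secLocal}

In this section, $X$ is an arithmetic variety of dimension $d$ satisfying $\mathbf R$, and $m:=d-1$. Then $X$ is normal, $X_\Q$ is smooth, and the fibers $X_p:=X\otimes\F_p$ are local complete intersections of pure dimension $m$. We denote by $L$ an ample line bundle, by $H$ the divisor of a section $s$ of $L$ that is non-zero on each component, and by $H_n$ the divisor of $s^n$. No metric intervenes.

\subsection{The geometric fibers}

The following lemma is classical. We recall its proof because we need it for $p$-torsion coefficients and for arbitrary sections.

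\begin{lemma}\label{fiber}
Let $W$ be a projective local complete intersection of pure dimension $m$ over an algebraically closed field, and $F$ a locally constant sheaf of finite abelian groups on $W$. Let $W_\sigma$ be the non-vanishing locus of a section $\sigma$ of an ample line bundle $L$. Then $H^i_c(W_\sigma,F)=0$ for $i<m$.
\end{lemma}

\begin{proof}
By the Hochschild--Serre spectral sequence of a Galois cover trivializing $F$, and by d\'evissage, we may assume that $F=\Z/\ell$ with $\ell$ prime. If $\ell$ is invertible, $F[m]$ is perverse, and the assertion is Artin's vanishing theorem on the affine scheme $W_\sigma$.

Suppose that $\ell=p$ is the characteristic. Define $\varphi:L^{-1}\to L^{-1}$ by $\varphi(x)=\sigma^{p-1}x^p$. We have an exact sequence of \'etale sheaves:
$$0\longrightarrow j_!\Z/p\longrightarrow L^{-1}\xrightarrow{\ \varphi-1\ }L^{-1}\longrightarrow0.$$
The iterate $\varphi^r$ factors through $L^{-p^r}$. Since $W$ is Cohen--Macaulay, $H^i(W,L^{-p^r})=0$ for $i<m$ and $r$ large. So $\varphi-1$ is bijective on $H^i(W,L^{-1})$ for $i<m$.
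\end{proof}

\subsection{Passing from the special fibers to the generic fiber}

\begin{proposition}\label{special}
Let $F$ be a locally constant sheaf of finite abelian groups on $X$. Then $H^i(X,H;F)=0$ for $i<m$, and the following map is injective:
$$H^m(X,H;F)\longrightarrow H^m(X(\C),H(\C);F).$$
\end{proposition}

The proof will use a uniform vanishing theorem for the derived exterior powers of the cotangent complex. Fix a prime $p$, and for $j,r\ge0$ let:
$$E_j:=\wedge^j\LL_{X/\Z}[-j]\quad\text{and}\quad K(j,r):=R\Gamma(X,E_j\otimes L^{-r})\otimes^{\mathbf L}_\Z\F_p.$$

\begin{lemma}\label{uniform}
There is an integer $n\geq 1$ such that $K(j,r)\in D^{\ge m}$ for every $j\ge0$ and every $r\ge n$.
\end{lemma}

\begin{proof}
Embed $X$ in a projective space $P$ over $\Z$. Let $I$ be its ideal and $N$ the restriction to $X_p$ of its normal bundle.

(1) \emph{The bundle $N$ is nef.} We use the Jacobian criterion in mixed characteristic, in the spirit of \cite{HJ24,Sai22}. Let $\phi$ be the endomorphism of $P$ raising the coordinates to the power $p$. On the standard affine charts, put $\delta(f):=(\phi^*f-f^p)/p$. For $f,g\in I$ and any function $u$, we have modulo $(I,p)$:
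$$\delta(f+g)\equiv\delta(f)+\delta(g)\quad\text{and}\quad\delta(uf)\equiv u^p\delta(f).$$
If $\mathrm{Fr}$ is the absolute Frobenius of $X_p$, the rule $f\mapsto(df,\delta(f))$ therefore defines a morphism of vector bundles:
\begin{equation}\label{jac}
\mathrm{Fr}^*N^\vee\longrightarrow \mathrm{Fr}^*(\Omega^1_{P|X_p})\oplus\cO_{X_p}.
\end{equation}

Let $x$ be a closed point of $X_p$ at which $X$ is regular, with maximal ideal $\fm$ in a chart of $P$. Suppose that $f\in I$ and that $df$ and $\delta(f)$ vanish at $x$. The first condition gives $f\equiv up \bmod\fm^2$ for some $u$. The map $\delta:\fm\to\kappa(x)$ is additive, kills $\fm^2$, and sends $up$ to $u(x)^p$. Hence $u\in\fm$, so that $f$ lies in $I\cap\fm^2$, which equals $\fm I$ by regularity. As $\kappa(x)$ is perfect, \eqref{jac} is injective on the fiber at $x$.

The tangent bundle of $P$ is globally generated. So $\mathrm{Fr}^*N$ is generated by global sections outside a finite set, hence generically on every curve. It is therefore nef, and so is $N$.

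(2) Since $\LL_{X/\Z}=[I/I^2\to\Omega^1_{P|X}]$, the derived restriction of $E_j$ to $X_p$ has a finite filtration with graded pieces:
$$\Omega^c_{P}\otimes(\Sym^{j-c}N)^\vee[-c],\qquad 0\le c\le j.$$
Only finitely many $\Omega^c_P$ are non-zero. By Serre duality on $X_p$, it is enough to show the following. For a fixed vector bundle $E$ on $X_p$, the higher cohomology of $E\otimes\Sym^bN\otimes L^r$ vanishes for all $b\ge0$ once $r$ is large.

On $\PP(N)$ the line bundles $\cO(1)$ and $L$ are nef, and $\cO(1)\otimes L$ is ample. Fujita's vanishing theorem, which holds in any characteristic \cite[1.4.35--36]{Laz04}, gives the vanishing for $b,r\ge n_0$, for some $n_0$. Serre's vanishing theorem handles the finitely many $b<n_0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{special}]
Let $\pi:X\to\Spec\Z$ be the structure map. By Lemma \ref{fiber}, $R\pi_*j_!F$ lies in $D^{\ge m}$. This gives the vanishing for $i<m$, and identifies $H^m(X,H;F)$ with the global sections of $R^m\pi_*j_!F$. It remains to prove, for each prime $p$, the injectivity of the specialization map:
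\begin{equation}\label{sp}
H^m(X_{\overline\F_p},H_{\overline\F_p};F)\longrightarrow H^m(X_{\C_p},H_{\C_p};F).
\end{equation}
Condition $\mathbf R$ passes to finite \'etale covers, and the cohomology below degree $m$ vanishes on both sides. As in Lemma \ref{fiber}, we may thus assume that $F=\Z/\ell$.

(1) \emph{The case $\ell\ne p$.} Over the strict henselization $S$ of $\Spec\Z$ at $p$, we use two results of Gabber, for which see \cite[Section 2]{Ill03} and \cite[Expos\'e XV]{ILO14}. The complex $\Z/\ell[d]$ is perverse on a flat local complete intersection of relative dimension $d-1$. Direct image with proper supports by an affine morphism is left exact for the perverse $t$-structure.

Applied to $(X\setminus H)_S\to S$, they show that the cohomology of $R\pi_*j_!F$ with supports in the closed point of $S$ vanishes in degrees $<d$. In degree $m$, this cohomology is the kernel of \eqref{sp}.

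(2) \emph{The case $\ell=p$.} Let $\cO$ be the ring of integers of $\C_p$, and $(A_{\inf},(\xi))$ the associated perfect prism. For a finitely generated ring $R$, let $\widehat R$ be the $p$-adic completion of $R\otimes\cO$. Let $\Delta(R)$ be the derived reduction modulo $p$ of the derived prismatic cohomology of $\widehat R$ over $A_{\inf}$. It is a derived $\xi$-complete complex, equipped with a Frobenius $\varphi$. Functorially in $R$, it has the following two properties.
\begin{enumerate}
\item[(a)] The complex $\Delta(R)/\xi$ has an increasing exhaustive filtration, indexed by $j\ge0$, with graded pieces $\wedge^j\LL_{R/\Z}[-j]\otimes^{\mathbf L}_\Z\cO/p$ \cite[Section 7.2]{BS22}.
\item[(b)] The map $\Delta(R)^{\varphi=1}\to\Delta(R)[1/\xi]^{\varphi=1}$ is identified with the restriction map from $R\Gamma(\Spec\widehat R,\Z/p)$ to $R\Gamma(\Spec\widehat R[1/p],\Z/p)$. See \cite[Theorem 9.1 and Remark 9.3]{BS22} and \cite[Theorem 4.10]{LL22}.
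\end{enumerate}

Choose $n$ as in Lemma \ref{uniform}. Define $\Delta(X)$ and $\Delta(H_n)$ as the \v Cech complexes of a finite affine covering of $X$, and let $M$ be the fiber of $\Delta(X)\to\Delta(H_n)$.

The schemes $\Spec\widehat R$ and $\Spec R\otimes\overline\F_p$ have the same cohomology \cite[Tag 09ZI]{Stacks}. By (b), the source of \eqref{sp} is therefore $H^m(M^{\varphi=1})$, and its map to $H^m(M)[1/\xi]$ factors through \eqref{sp}. It is enough to prove that this last map is injective. This will follow from:
\begin{equation}\label{HT}
M/\xi\in D^{\ge m}.
\end{equation}
Indeed \eqref{HT} and completeness show that $M\in D^{\ge m}$, so that $H^m(M^{\varphi=1})$ embeds in $H^m(M)$. Moreover the vanishing of $H^{m-1}(M/\xi)$ shows that $H^m(M)$ has no $\xi$-torsion.

By (a), the graded pieces of $M/\xi$ are obtained by tensoring with $\cO/p$ the fibers of the maps:
\begin{equation}\label{gr}
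R\Gamma(X,E_j)\longrightarrow R\Gamma(H_n,\wedge^j\LL_{H_n/\Z}[-j]).
\end{equation}
Consider the transitivity triangle $\LL_{X/\Z|H_n}\to\LL_{H_n/\Z}\to L^{-n}_{|H_n}[1]$. It gives a finite filtration of $\wedge^j\LL_{H_n/\Z}[-j]$ with graded pieces:
$$E_{j-a}\otimes L^{-an}\otimes^{\mathbf L}\cO_{H_n},\qquad0\le a\le j,$$
and \eqref{gr} is induced by the first step $a=0$. Now $\cO_{H_n}$ is the cone of $L^{-n}\to\cO_X$. So the fiber of \eqref{gr}, reduced modulo $p$, is an iterated extension of the complexes:
$$K(j,n),\qquad K(j-a,an)[-1],\qquad K(j-a,(a+1)n),\qquad 1\le a\le j.$$
They all lie in $D^{\ge m}$ by Lemma \ref{uniform}. As $\cO/p$ is flat over $\F_p$, this proves \eqref{HT}.
\end{proof}

\subsection{Covers}

The non-abelian counterpart of Proposition \ref{special} reads as follows.

\begin{proposition}\label{covers}
Assume that $d\ge3$. Restriction of finite \'etale covers from $X$ to $H$ is fully faithful. A finite \'etale cover $Y$ of $H$ extends to $X$ as soon as $Y(\C)$ extends to a covering of $X(\C)$.
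\end{proposition}

\begin{proof}
As $m\ge2$, the relative cohomology vanishes in degrees $0$ and $1$ on every finite \'etale cover of $X$ or of $X_\Qb$. So the inverse image of $H$ in a connected cover is connected. This gives full faithfulness, both over $\Z$ and over $\Qb$. We may assume that $X$, and hence $H$, is connected.

By the Riemann existence theorem, $Y_\Qb$ extends to $X_\Qb$. By full faithfulness and Galois descent, $Y_\Q$ extends to a cover of $X_\Q$. Let $\cB$ be the integral closure of $\cO_X$ in this cover. Let $\cA$ be the finite \'etale algebra that extends $Y$ to the formal completion $\widehat X$ of $X$ along $H$. The algebras $\cA$ and $\cB$ are compatibly identified over the schemes $H_{n,\Q}$. We shall extend this identification to $\widehat X$.

(1) \emph{Bounding denominators.} Choose $k$ such that $\cB\otimes L^k$ is generated by global sections $\sigma_1,\dots,\sigma_r$. The groups $\Lambda_n:=H^0(H_n,\cA\otimes L^k)$ fit into exact sequences:
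$$0\to H^0(H,\cA\otimes L^{k-n})\to\Lambda_{n+1}\to\Lambda_n\to H^1(H,\cA\otimes L^{k-n}).$$
The relative dualizing complex of $H$ over $\Z$ is $\omega_H[d-2]$, with $\omega_H$ invertible. By duality and Serre vanishing, there is an $n_0$ such that, for $n\ge n_0$:
$$R\Gamma(H,\cA\otimes L^{k-n})\simeq R\mathrm{Hom}\big(H^0(H,\cA^\vee\otimes\omega_H\otimes L^{n-k}),\Z\big)[2-d].$$
In this range, the first group of the exact sequence is zero and the last one is torsion free.

Each $\sigma_i$ defines compatible elements of the groups $\Lambda_n\otimes\Q$. Choose $e\ge1$ such that every $e\sigma_i$ comes from $\Lambda_{n_0}$. The successive obstructions to lifting to $\Lambda_{n_0+1},\Lambda_{n_0+2},\dots$ are torsion, hence zero. So $e\sigma_i$ comes from a section $\widehat\sigma_i$ of $\cA\otimes L^k$ over $\widehat X$.

(2) \emph{Comparing the algebras.} Every finite subset of $X$ lies in an affine open subset on which $L$ is trivial. So $H$ is covered by such open sets $\Spec R$ whose intersection with $H$ is connected and meets $H_\Q$. By excellence, the $s$-adic completion $R'$ of $R$ is a normal domain, and the finite torsion free $R'$-algebras $A$ and $B$ defined by $\cA$ and $\cB$ are normal.

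By Krull's intersection theorem over $R'\otimes\Q$, both algebras embed in the ring:
$$\varprojlim_n\,(A/s^n)\otimes\Q=\varprojlim_n\,(B/s^n)\otimes\Q.$$
In this ring we have $eB\subset A$ by (1). As $A$ and $B$ are normal and finite of the same rank over $R'$, it follows that $A=B$. These identifications are all given by $\sigma_i\mapsto e^{-1}\widehat\sigma_i$, so they glue over $\widehat X$.

Thus $\cB$ is \'etale along $H$ and restricts to $Y$. Its branch locus lies in finitely many fibers and is disjoint from the ample divisor $H$, so it is finite. By purity for local complete intersections of dimension at least $3$ \cite[X.3.4]{SGA2}, it is empty.
\end{proof}

\section{Constructible sheaves on the affine line over $\Z$}\label{secLine}

We denote by $t$ the coordinate on $\A^1_\Z$ and by $O$ the section $t=0$. In this section, we show that a section of a constructible sheaf given along $O$ and over the disk $D$ extends to the whole complex line.

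\subsection{The extension theorem}

We shall use twice the following observation.

\begin{lemma}\label{meets}
Let $c$ be a closed point of $\A^1_\Q$ whose closure in $\A^1_\Z$ does not meet $O$. Then one of the complex points of $c$ lies in $D$.
\end{lemma}

\begin{proof}
View $c$ as an algebraic number. The hypothesis says that $c$ is a unit in $\Z[c]$. So $1/c$ is a non-zero algebraic integer, and its norm has absolute value at least $1$.
\end{proof}

\begin{theorem}\label{extension}
Let $V$ be an open subscheme of $\A^1_\Z$ containing $\A^1_\Q$ and $O$. Let $\cT$ be a constructible sheaf of sets on $V$, and $\cT^{\rm an}$ the associated sheaf on $\C$. Let $\tau$ be a section of $\cT_{|O}$, and $\tau_0$ the element it defines in the stalk $\cT^{\rm an}_0$.

If $\tau_0$ is the germ of a section of $\cT^{\rm an}$ over $D$, then it is the germ of a section over $\C$.
\end{theorem}

\begin{proof}
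The given section over $D$ extends to a section $\tau'$ over an open disk $D'$ of radius $>1$.

(1) The open set $V$ contains $\Spec\Z[t,1/h]$ for some $h$ with $h(0)=1$. By \cite[Tag 09ZH]{Stacks}, $\tau$ extends to the henselization of this scheme along $O$. So it extends to a section $\sigma$ of $\cT$ over some $V'=\Spec R$, \'etale over $V$, with $R/t=\Z$. We may take $V'$ connected. Then $R$ is a regular domain, and it embeds in its $t$-adic completion $\Z[[t]]$.

(2) Let $\Sigma\subset\A^1_\Q$ be a finite set of closed points, containing $0$, outside which $\cT_\Q$ is represented by a finite \'etale cover $E\to\A^1_\Q\setminus\Sigma$. Over the complement of $\Sigma$, the section $\sigma$ takes values in a connected component $E_1$ of $E$, and $\Q(E_1)\subset\Frac R$. We claim that $E_1$ has degree one.

Let $g$ be a generator of $\Q(E_1)$ over $\Q(t)$ that is integral over $\Z[t]$. As $R$ is normal, we have:
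$$g\in R\subset\Z[[t]].$$
The sections $\tau'$ and $\sigma$ have the same germ at $0$, and $D'\setminus\Sigma(\C)$ is connected. So $\tau'$ defines a holomorphic section of $E_1(\C)$ over $D'\setminus\Sigma(\C)$. The function $g\circ\tau'$ is integral over $\C[t]$, hence extends holomorphically to $D'$, and its Taylor series at $0$ is $g$. The coefficients of $g$ are thus integers that tend to $0$. So $g\in\Z[t]$, which proves the claim.

(3) The component $E_1$ is therefore a section $\tau_1$ of $\cT$ over $\A^1_\Q\setminus\Sigma$, which agrees with $\sigma$ and with $\tau'$ where they are defined. It remains to extend $\tau_1^{\rm an}$ across the complex points of each $c\in\Sigma$.

Suppose that the closure of $c$ meets $O$. The image of $V'$ is open and contains $O$, so it contains $c$. Then $\sigma$ provides the extension. For $c=0$, its germ is $\tau_0$.

Otherwise, by Lemma \ref{meets}, some complex point of $c$ lies in $D$, and $\tau'$ provides the extension across that point. The existence of an extension across a complex point of $c$ means that $\tau_1$ lies in the image of the specialization map $\cT_{\bar c}\to\cT_{\bar\eta}$, where $\bar\eta$ is a geometric generic point. As $\cT$ and $\tau_1$ are defined over $\Q$, this condition depends only on $c$. So it holds at all the complex points of $c$.
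\end{proof}

\subsection{Application to torsors in families}

\begin{corollary}\label{torsors}
Let $f:\cF\to\A^1_\Z$ be a projective morphism whose generic fiber is smooth, and let $Y$ be a $G$-torsor on $f^{-1}(O)$. If $Y(\C)$ extends to a $G$-torsor on $f^{-1}(D)\subset\cF(\C)$, then it extends to a $G$-torsor on $\cF(\C)$.
\end{corollary}

\begin{proof}
By proper base change, $Y$ defines a section along $O$ of the constructible sheaf $\cT:=R^1f_*G$. By Theorem \ref{extension}, its germ at $0$ extends to a section $\theta$ of $\cT^{\rm an}$ over $\C$. It is enough to represent $\theta$ by a torsor on $\cF(\C)$.

The map $\cF(\C)\to\C$ is a locally trivial fibration outside a finite set $\Sigma$. Cover $\C$ by two half-planes and finitely many strips, all open and parallel. We arrange that each of these pieces contains at most one point of $\Sigma$, that only consecutive pieces meet, and that their intersections avoid $\Sigma$.

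The section $\theta$ is represented by a torsor over a small disk around any given point. By local triviality, it is represented by a torsor over each piece. Two consecutive torsors are isomorphic on a fiber over the intersection of their pieces, hence over the whole intersection. There are no triple intersections, so any choice of isomorphisms glues these torsors.
\end{proof}

For a pencil, torsors on the total space come from the ambient variety.

\begin{lemma}\label{descend}
Let $W$ be a smooth projective complex variety of pure dimension at least $2$. Let $s$ and $s'$ be sections of an ample line bundle, with $s'$ transversal. Then every $G$-torsor on $\{(x,t)\in W\times\C\mid s(x)+ts'(x)=0\}$ is the pull-back of a $G$-torsor on $W$.
\end{lemma}

\begin{proof}
We may assume $W$ connected. Let $Z\subset W\times\PP^1$ be defined by $t_0s+t_1s'=0$. Over a small disk around $\infty$, the map $Z\to\PP^1$ is a trivial fibration with connected fibers. By ampleness, $s$ and $s'$ have a common zero $b$. The monodromy of the torsor around the fiber at $\infty$ may be computed on $\{b\}\times\C$, so it is trivial. The torsor thus extends to $Z$. It descends to $W$, since $Z\to W$ is proper and its fibers are points or projective lines.
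\end{proof}

\section{Pencils and the arithmetic Lefschetz theorems}\label{secPencil}

We return to the notation of Section \ref{secLocal}. We first prove a Lefschetz theorem in which the Archimedean tube is defined by a pencil. Theorems \ref{thmA} and \ref{thmB} follow by choosing the pencil suitably.

\subsection{The tube defined by a pencil}

Let $s'$ be a section of $L$ over $X$ that is transversal. Consider the scheme:
$$Z:=\{t_0s+t_1s'=0\}\subset X\times\PP^1_\Z,$$
with its projections $q:Z\to X$ and $f:Z\to\PP^1_\Z$. With $t:=t_1/t_0$, we have $f^{-1}(O)=H$. We let:
$$Z_D:=f^{-1}(D)\subset Z(\C).$$

\begin{proposition}\label{pencil}
(1) For every locally constant sheaf $F$ of finite abelian groups on $X$, the map $H^m(X,j_!F)\to H^m(Z_D,q^*j_!F)$ is injective.

(2) Assume that $d\ge3$, and let $Y$ be a $G$-torsor on $H$. If $Y(\C)$ extends to $Z_D$, then $Y$ extends to $X$.
\end{proposition}

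\begin{proof}
In (2), the torsor $Y(\C)$ extends to $f^{-1}(\C)$ by Corollary \ref{torsors}, hence to $X(\C)$ by Lemma \ref{descend}. So $Y$ extends to $X$ by Proposition \ref{covers}.

To prove (1), let $\cK:=Rf_*q^*j_!F$. The map $q$ is proper, and is an isomorphism over $X\setminus H$. Consequently:
$$H^m(X,j_!F)=H^m(\PP^1_\Z,\cK).$$
The complex $\cK$ has the following properties.
\begin{enumerate}
\item[(a)] It vanishes along $O$.
\item[(b)] It lies in $D^{\ge m-1}$. Indeed, let $(t_0:t_1)$ be a geometric point of $\PP^1_\Z$, let $W$ be the corresponding geometric fiber of $X$, and let $\sigma:=t_0s+t_1s'$. The stalk of $\cK$ at this point is $R\Gamma_c(W_s\setminus W_{s\sigma},F)$, and Lemma \ref{fiber} applies to both $W_s$ and $W_{s\sigma}$.
\item[(c)] Its cohomology sheaves are locally constant near $\infty\in\PP^1(\C)$. Indeed $f$ is smooth and proper there, and $q^{-1}(H)$ is there the constant family with fiber $\{s=s'=0\}$.
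\end{enumerate}

Let $\alpha\in H^m(\PP^1_\Z,\cK)$ be a class whose restriction to $D$ vanishes. Let $\Phi$ be the support of the section of $\cH^m(\cK)$ defined by $\alpha$. It is closed, and disjoint from $O$ by (a). So it contains no fiber of $\PP^1_\Z$, and $\Phi(\C)$ is finite. By (c), $\infty\notin\Phi(\C)$, and by hypothesis $\Phi(\C)$ does not meet $D$. Lemma \ref{meets} shows that $\Phi_\Q$ is empty. Thus $V:=\PP^1_\Z\setminus\Phi$ contains $\PP^1_\Q$ and $O$.

Let $\cG:=\cH^{m-1}(\cK)$. By (b) we have an exact sequence:
$$0\longrightarrow H^1(V,\cG)\longrightarrow H^m(V,\cK)\longrightarrow H^0(V,\cH^m(\cK)),$$
and a similar one over $D$. So $\alpha_{|V}$ is the class of a $\cG$-torsor $\cT$, and $\cT^{\rm an}$ has a section over $D$. The sheaf $\cT$ is constructible, and by (a) its restriction to $O$ is the one-point sheaf.

By Theorem \ref{extension}, $\cT^{\rm an}$ has a section over $\C$. By (c), this section extends across $\infty$. Hence $\alpha$ vanishes in:
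$$H^m(\PP^1(\C),\cK)=H^m(X(\C),H(\C);F).$$
Proposition \ref{special} now gives $\alpha=0$.
\end{proof}

\subsection{Small transversal sections and the proof of Theorem \ref{thmA}}

\subsubsection{}\label{small} Let $\Lb$ be ample, and let $r_n=O(n^m)$ be the rank of $H^0(X,L^n)$. For $n$ large, the non-transversal sections of $L^n$ over $X_\C$ are the zeros of a non-zero homogeneous polynomial $\Disc_n$. Its degree $\delta_n$ is the top Chern number of the bundle of $1$-jets of $L^n$ \cite{GKZ94}, so that $\delta_n=O(n^m)$.

Choose a basis of $H^0(X,L^n)$ of sup norm at most $e^{-\varepsilon n}$. The polynomial $\Disc_n$ cannot vanish on all the combinations of this basis with coefficients in $\{0,\dots,\delta_n\}$. So there is a transversal section $s'_n\in H^0(X,L^n)$ such that:
$$\|s'_n\|_{\sup}\le\theta_n:=r_n\delta_ne^{-\varepsilon n}.$$

\begin{proof}[Proof of Theorem \ref{thmA}]
The vanishing for $i<d-1$ and the full faithfulness are contained in Propositions \ref{special} and \ref{covers}.

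Take $n$ large, so that $\theta_n<1$, and consider the pencil defined by $s^n$ and $s'_n$. Replacing $H$ by $H_n$ does not change its \'etale topology. For $(x,t)\in Z_D$ we have:
$$\|s(x)\|^n=|t|\,\|s'_n(x)\|<1.$$
Thus $q(Z_D)\subset T$. A relative class that vanishes on $T$ vanishes on $Z_D$, and a cover that extends to $T$ extends to $Z_D$. The remaining assertions follow from Proposition \ref{pencil}, applied to each connected component of $X$.
\end{proof}

\subsection{Proof of Theorem \ref{thmB}}

\subsubsection{} Under the hypothesis of (1), the map $Z(\C)\to\PP^1(\C)$ is smooth and proper over a neighborhood of $D$. So the inclusion of $H(\C)$ in $Z_D$ is a homotopy equivalence. The subspace:
$$q^{-1}(H(\C))\cap Z_D=\big(H(\C)\times\{0\}\big)\cup\big(\{s=s'=0\}\times D\big)$$
also retracts by deformation onto $H(\C)$. Therefore $H^m(Z_D,q^*j_!F)=0$, and every torsor on $H(\C)$ extends to $Z_D$. By Propositions \ref{special}, \ref{covers} and \ref{pencil}, $H$ is a Lefschetz divisor.

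\subsubsection{} To prove (2), we keep the notation of \ref{small}. Call $s\in H^0(X,L^n)$ \emph{bad} if $\Disc_n(s+ts'_n)=0$ for some $t\in D$. By (1), it is enough to show that the proportion of bad sections tends to $0$.

For any $s$, the polynomial $t\mapsto\Disc_n(s+ts'_n)$ has degree exactly $\delta_n$. Each of its roots is within distance $1$ of at most three integers. So each coset $s+\Z s'_n$ contains at most $3\delta_n$ bad sections.

Let $N_n(\rho)$ be the number of sections of norm at most $\rho$, and $b_n$ the number of bad sections of norm at most $1$. Consider the map $(s,i)\mapsto s+is'_n$, where $s$ is such a bad section and $i$ is an integer with $0\le i\le\theta_n^{-1/2}$. Its fibers have at most $3\delta_n$ elements, so that:
$$b_n\,\theta_n^{-1/2}\le3\delta_n\,N_n(1+\theta_n^{1/2}).$$

The lattice $H^0(X,L^n)$ has a fundamental domain contained in the ball of radius $\theta_n$. Comparing volumes, we obtain:
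$$\frac{N_n(1+\theta_n^{1/2})}{N_n(1)}\le\Big(\frac{1+\theta_n^{1/2}+\theta_n}{1-\theta_n}\Big)^{r_n}.$$
Here $\theta_n$ decreases exponentially, while $r_n$ and $\delta_n$ grow polynomially. So the right-hand side tends to $1$, and $b_n/N_n(1)=O(\delta_n\theta_n^{1/2})$ tends to $0$. \qed

\section{Applications: \'etale fundamental groups of arithmetic surfaces}\label{secAppl}

Theorem \ref{thmB} concerns the divisor itself, and resolving its singularities may enlarge its fundamental group. In this section we pass to regular models. At the large primes, a sieve leaves only nodes, which are harmless. At the remaining primes, we move in a direction that is $p$-adically so small that a semistable model is carried along.

\subsection{Families of curves that are nodal in codimension one}

\subsubsection{} Let $S$ be an open subscheme of $\A^N_\Q$ whose complement has codimension at least $2$. Let $C\subset\PP^r\times S$ be a closed subscheme, flat over $S$, whose geometric fibers are connected nodal curves and whose generic fiber is smooth. We choose equations $F_i(a;x)$ for $C$ that are homogeneous in $x$ and have coefficients in $\Z[a_1,\dots,a_N]$. We also fix a non-zero vector $v\in\Z^N$, and denote by $\ell_a$ the affine line through $a$ with direction $v$.

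\begin{proposition}\label{family}
For $a\in\Z^N$ outside a set of density zero, the line $\ell_a$ lies in $S$, the curve $C_a$ is smooth, and the following holds. Let $K\subset\C$ be a number field and $Y$ a $G$-torsor on a regular projective model of $C_{a,K}$ over $\cO_K$. Then the torsor induced by $Y$ on $C_a(\C)$ extends to $(C\times_S\ell_a)(\C)$.
\end{proposition}

The small primes are handled by the next lemma.

\begin{lemma}\label{ball}
Let $a_0\in\Z_p^N\cap S(\Q_p)$ be such that $C_{a_0}$ is smooth. There exist a finite extension $E$ of $\Q_p$ with residue field $\kappa$, a blow-up $P'$ of $\PP^r_{\cO_E}$ along an ideal containing a power of $p$, and an integer $k$, with the following properties.
\begin{enumerate}
\item[(i)] The closure $\cR$ of $C_{a_0,E}$ in $P'$ is semistable.
\item[(ii)] Let $a\in a_0+p^k\Z_p^N$ and $w\in p^k\Z_p^N$ be such that the line $t\mapsto a+tw$ lies in $S_{\Q_p}$. Then the special fiber of the closure in $P'\times\A^1$ of the family $(C_{a+tw})_t$ is a subscheme of $\cR_\kappa\times\A^1$.
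\end{enumerate}
\end{lemma}

\begin{proof}
Over a suitable $E$, the closure $\overline C$ of $C_{a_0,E}$ in $\PP^r_{\cO_E}$ is dominated by a regular semistable model $\cR$ \cite{Liu06}. The curves contracted by $\cR\to\overline C$ have a negative definite intersection matrix, so some vertical divisor is ample relative to $\overline C$. Hence $\cR$ is the blow-up of an ideal of $\overline C$ containing a power of $p$. Blowing up the inverse image of this ideal in $\cO_{\PP^r}$ gives $P'$.

The ideal of $\cR$ in $P'$ is the $p$-saturation of the ideal generated by the $F_i(a_0;x)$. So there is an integer $c$ such that every local equation $g$ of $\cR$ satisfies a relation $p^cg=\sum b_iF_i(a_0;x)$. Take $k=c+1$. Then:
$$\sum b_iF_i(a+tw;x)=p^c(g+ph)$$
for some local function $h$ on $P'\times\A^1$. The closure of the family is flat over $\cO_E$, so $g+ph$ vanishes on it. Thus $g$ vanishes on its special fiber.
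\end{proof}

\begin{proof}[Proof of Proposition \ref{family}]
Let $\varepsilon>0$. We show that the exceptional set has upper density at most $2\varepsilon$.

(1) \emph{The large primes.} The equations $F_i$ define a flat family of nodal curves outside a closed subset of $\A^N_\Z$ whose generic fiber has codimension at least $2$. By Ekedahl's sieve \cite{Eke91}, the set of $a$ that reduce into this subset modulo some prime $p>p_0$ has upper density at most $\varepsilon$, if $p_0$ is large enough. We discard these $a$.

(2) \emph{The small primes.} For $p\le p_0$, the points $a_0$ to which Lemma \ref{ball} applies form an open subset of full measure in $\Z_p^N$. For each such $p$ we may therefore select finitely many balls $a_0+p^k\Z_p^N$, in such a way that, outside a set of density at most $\varepsilon$, the point $a$ lies in a selected ball for every $p\le p_0$. We discard the other $a$.

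Let $M\ge1$ be an integer divisible by all the $p^k$ that occur. Let $K_0$ be a number field such that, for each $p\leq p_0$, every completion of $K_0$ above $p$ contains all the fields $E$ that occur for $p$.

(3) \emph{The Archimedean place.} We discard the $a$ for which $\ell_a$ is not contained in $S$, or carries no smooth fiber. They lie in a proper subvariety.

On any other line, the number of singular fibers is bounded by a constant $\delta$. So a coset of $\Z v$ on this line contains at most $(2M+1)\delta$ points $a$ such that $C_{a+tMv}$ is singular for some $t\in D$. Only $O(B^{N-1})$ cosets of $\Z v$ meet $[-B,B]^N$. These points therefore have density zero, and we discard them too.

(4) \emph{Conclusion.} Let $a$ be one of the remaining points, and let $K$ and $Y$ be as in the statement. By purity, all the regular projective models of $C_{a,K}$ have the same \'etale covers. After enlarging $K$, we may assume that it contains $K_0$.

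At each prime $\fp$ of $K$ above some $p\le p_0$, a selected ball containing $a$ provides an ideal on $\PP^r_{\cO_{K_\fp}}$ that contains a power of $p$. These ideals come from a single ideal on $\PP^r_{\cO_K}$, which is trivial at the other primes. Let $P''$ be its blow-up. Let $\cH\subset P''$ be the closure of $C_{a,K}$, and let $\cF\subset P''\times\A^1$ be the closure of the family $(C_{a+tMv})_t$ over $K$. We denote by $\cF_0$ its fiber over $O$.

We claim that $\cH$ is semistable and has the same support as $\cF_0$. Away from the primes $p\le p_0$, both schemes are defined by the $F_i(a;x)$, and the claim follows from (1). At a prime $\fp$ above $p\le p_0$, Lemma \ref{ball} gives inclusions of schemes:
$$\cH_\fp\subset\cF_{0,\fp}\subset\cR_\kappa\otimes\kappa(\fp).$$
The two extreme terms are flat degenerations of two members of the flat family $C\to S$. So they have the same Hilbert polynomial for an ample line bundle on $P'$, and they are equal. This proves the claim.

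The geometric fibers of the minimal resolution of $\cH$ are points or chains of projective lines. Hence $Y$ descends to $\cH$, and defines a torsor on $\cF_0$. Now view $\cF$ as a projective scheme over $\A^1_\Z$. The space $\cF(\C)$ is a disjoint union of copies of $(C\times_S\ell_a)(\C)$, indexed by the embeddings of $K$ in $\C$. By (3) it is a trivial fibration over $D$. Corollary \ref{torsors} therefore applies, and completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thmC}}

\subsubsection{} In (1), let $S$ be the open set of non-zero sections of $L$ whose divisor is nodal. A general pencil in $|L|$ is a Lefschetz pencil \cite[XVII]{SGA7}, so the complement of $S$ has codimension at least $2$. Take for $v$ a transversal section.

Let $a$ be as in Proposition \ref{family}. By Lemma \ref{descend}, the restriction to $C_a(\C)$ of any $G$-torsor on $\cC$ extends to $X(\C)$. So the kernel of the surjection $\pie(C_{a,\Qb})\to\pie(X_\Qb)$ has trivial image in every finite quotient of $\pie(\cC)$. This is the assertion.

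\subsubsection{} In (2), let $S$ be the set of polynomials without a triple root, and $C\to S$ the corresponding family of double covers of $\PP^1$. Take for $v$ the constant polynomial $1$.

The surface $C\times_S\ell_a$ is smooth and irreducible. It contains as an open subset the surface:
$$y^2=x^{2g+1}+a_1x^{2g}+\dots+a_{2g+1}+t,$$
which is an affine plane. So it is simply connected over $\C$. By Proposition \ref{family}, for $a$ outside a set of density zero, $\pie(C_{a,\Qb})$ has trivial image in $\pie(\cC)$.

As $\cC$ is normal, $\pie(\cC)$ is a quotient of $\pie(C_{a,K})$. The latter is generated by $\pie(C_{a,\Qb})$ and by the Galois group of the point at infinity. This point extends to a section of $\cC\to\Spec\cO_K$. The map $\pie(\Spec\cO_K)\to\pie(\cC)$ induced by the section is therefore surjective, hence an isomorphism. \qed

\subsection{Proof of Theorem \ref{thmD}}

\subsubsection{} We first carry out the construction of Godeaux and Serre \cite{Ser58} over $\Z$. We may assume that $G$ is not trivial. Let $G$ act on the projective space $P=\PP^n_\Z$ of lines in $\Z[G]^4$, so that $n=4|G|-1$. Let $Q:=P/G$.

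Over any field, an eigenspace of an element $g\ne1$ has dimension at most $2|G|$. So the locus where $G$ does not act freely has codimension at least $4$ in every fiber. Its image $W\subset Q$ has Krull dimension at most $n-3$. Over $Q\setminus W$, the map $P\to Q$ is a $G$-torsor. A basis vector of $\Z[G]^4$ defines a section $x$ of $Q\setminus W$ over $\Spec\Z$.

We choose successively $n-2$ sections of high powers of an ample line bundle on $Q$, all vanishing along $x$. Let $Q'$ be the zero scheme of the sections already chosen. We require of the next one that it vanish on no component of $Q'\cap W$, and that it cut a smooth divisor on $(Q'\setminus W)_\Q$.

The first requirement follows from non-vanishing at finitely many closed points outside $x$. For a high power, it thus holds on a coset of a subgroup of finite index in the lattice of sections vanishing along $x$. Such a coset is Zariski dense. The second requirement holds on a dense Zariski open set, by Bertini's theorem. So the choice is possible.

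The final zero scheme $\cX$ is projective over $\Z$ and disjoint from $W$, so it carries a $G$-torsor. Its generic fiber $X$ is a smooth surface through $x_\Q$. The inverse image of $X$ in $P_\Q$ is a smooth complete intersection, hence is geometrically connected and simply connected. Thus $X$ is geometrically connected, and the torsor induces an isomorphism:
$$\pie(X_\Qb)\simeq G.$$

\subsubsection{} Let $X'$ be the blow-up of $X$ at $x_\Q$, and $L$ a very ample line bundle on $X'$ of degree one on the exceptional curve. Choose a curve $C_a$ in $|L|$ as in Theorem \ref{thmC} (1). It meets the exceptional curve in a rational point. Let $\cC$ be a regular projective model of $C_a$ over $\Z$ such that $C_a\to X$ extends to a morphism $\cC\to\cX$. The rational point extends to a section of $\cC$.

The torsor on $\cX$ defines the second of the following morphisms:
$$\pie(C_{a,\Qb})\longrightarrow\pie(\cC)\longrightarrow G.$$
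Their composition is the surjection onto $\pie(X'_\Qb)=G$. The first morphism is surjective, because $\cC$ is normal and has a section, and $\Spec\Z$ is simply connected. By Theorem \ref{thmC}, it factors through $G$. So $\pie(\cC)\simeq G$. \qed

\end{document}
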